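\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\Fq{\mathbf F_q}
\newcommand\BZ{\mathbf Z}
\newcommand\BQ{\mathbf Q}
\newcommand\BC{\mathbf C}
\newcommand\Qab{\mathbf Q^{\mathrm{ab}}}
\newcommand\CA{\mathcal A}
\newcommand\CH{\mathcal H}
\newcommand\CK{\mathcal K}
\newcommand\CL{\mathcal L}
\newcommand\CN{\mathcal N}
\newcommand\CP{\mathcal P}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Sh{\operatorname{Sh}}
\newcommand\Reg{\operatorname{Reg}}
\newcommand\End{\operatorname{End}}
\newcommand\iv{^{-1}}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\lp{\langle}
\newcommand\rp{\rangle}
\newcommand\para[1]{\par\medskip\textbf{#1}\ }
\newenvironment{stm}[1]
 {\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\begin{document}
\title[Lusztig's conjecture]{Lusztig's conjecture for finite reductive
groups with arbitrary center}
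\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $G$ be a connected reductive group over $\Fq$ with Frobenius map
$F$. We show that the characteristic functions of the $F$-stable
character sheaves are, up to roots of unity, the almost characters of
$G^F$, defined as the Shintani descents of the $F$-stable irreducible
characters of $G^{F^m}$. Here $m$ is any multiple of an integer
depending only on the root datum. Nothing is assumed about the center,
the characteristic or $q$. We determine which roots of unity occur.
\end{abstract}
\maketitle
\addtocounter{section}{-1}

\section{Introduction}

Let $G$ be a connected reductive group defined over a finite field
$\Fq$ of characteristic $p$, with Frobenius map $F$. Lusztig's
conjecture predicts that the characteristic functions of the $F$-stable
character sheaves are scalar multiples of the almost characters of
$G^F$. When the center is connected, almost characters are defined by
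Lusztig's Fourier matrices. In that case Shoji showed that they are the
Shintani descents of the $F$-stable irreducible characters of $G^{F^m}$
for sufficiently divisible $m$ [S1], and he proved the conjecture [S2].
For an arbitrary center he proposed to take the description by Shintani
descent as the definition (see the introduction of [B]). In this form he
proved the conjecture for $SL_n(\Fq)$ with $p$ large, and computed the
scalars [S3, S4].

For other groups with disconnected center the results concern explicit
Fourier transforms and large $q$. Waldspurger [W] treated symplectic and
orthogonal groups. Bonnaf\'e [B] treated all groups of type $A$, and
asked whether his Fourier transforms for $SU_n$ are Shintani descents.
Gaitsgory, Rozenblyum and Varshavsky [GRV] have now removed the
restriction on $q$ from Lusztig's comparison of the two inductions [L3].
Cotner [Co] has shown that Lusztig induction commutes with the
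Glauberman correspondence. Geck [G2] conjectures that the characteristic
functions are also compatible with this correspondence, and proves a
version of this for large $p$ and $q$ when the derived group is simply
connected.

In this paper we prove the conjecture, in Shoji's formulation, for every
connected reductive group and all $p$ and $q$ (Theorem 6.1). This covers
$SL_n$ in small characteristic, $SU_n$, the spin groups and the simply
connected groups of types $E_6$ and $E_7$. The divisibility required of
$m$ depends only on the root datum. The scalars are roots of unity, and
we express their $m$-th powers through the twisting operator. After
normalization, the multiplicities of the irreducible characters in the
characteristic functions belong to a finite set independent of $p$ and
$q$. We also obtain the identity conjectured by Geck for all $G$, $p$
and $q$, under a stronger congruence on the auxiliary prime than the one
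he proposes. In type $A$ this gives Bonnaf\'e's explicit formulas for
every $q$ (Corollary 6.2). For general $G$ we do not obtain a closed
formula for the multiplicities.

The proof does not use the case of connected center. We write the
regular character of $G^F$ as the Shintani descent of a virtual
principal series module, and convolve this module with a character sheaf
$A$. This expresses $|G^F|\chi_A$ as an integral combination of Shintani
descents. Replacing $F$ by $F^r$ for infinitely many primes $r$, we show
that the factor $|G^F|$ can be cancelled. Since $\chi_A$ has norm one,
the combination then has a single term.

Convolution was used to study Shintani descent by Deshpande [De1, De2],
who proved the analogous theorem for unipotent and solvable groups.
Section 3 rests on the Shintani descent identity of Asai and
Digne--Michel (see [DM]). The passage from $F$ to $F^r$ by the
Glauberman correspondence follows Digne [D], Cotner and Geck.

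\par\bigskip\noindent
{\bf Some notations.}
We identify $\bar\BQ_l$ with $\BC$. We write $\zeta_n$ for a primitive
$n$-th root of unity, $\Qab$ for the field generated by all roots of
unity, and $\CA$ for its ring of integers. For $0\ne a\in\CA$ the mean
of the conjugates of $|a|^2$ is at least $1$, and $|a|=1$ only if $a$ is
a root of unity. For a finite group $\Gamma$, $C(\Gamma)$ is the space
of class functions with its Hermitian product $\lp\ ,\ \rp$. For
functions on $\Gamma$ we put $(f*f')(g)=\sum_hf(gh\iv)f'(h)$. A positive
integer is called \emph{uniform} if it can be chosen to depend only on
the root datum of $G$.

\par\bigskip
{\bf Contents}
\par\medskip
1. Exponential sums
\par 2. Shintani descent
\par 3. Descent of the principal series
\par 4. The Glauberman correspondence
\par 5. Character sheaves
\par 6. Lusztig's conjecture
\par 7. Proof of Theorem 6.1

\section{Exponential sums}

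\para{1.1.}
Choose a complement $M_1$ to the group of roots of unity in the unit
circle, and put $M=\mathbf R_{>0}\times M_1$. This group is uniquely
divisible and stable under complex conjugation. Every $\lambda\in\BC^*$
is uniquely $\zeta\mu$ with $\zeta$ a root of unity and $\mu\in M$. For
an abelian group $V$, let $V[M]$ be the group of finite sums
$a=\sum a_\mu[\mu]$ with $a_\mu\in V$. If $V$ lies in a complex vector
space, put $a(n)=\sum\mu^na_\mu$. We use two known theorems.

\par\medskip\noindent
(1.1.1) (Skolem--Mahler--Lech [Le]) If $0\ne a\in\BC[M]$, then $a(n)=0$
for only finitely many $n\ge0$.

\par\medskip\noindent
(1.1.2) (Corvaja--Zannier [CZ]) Let $a,d\in\BC[M]$, and let $R$ be a
finitely generated subring of $\BC$. If $d(n)\ne0$ and $a(n)/d(n)\in R$
for infinitely many $n\ge0$, then $d$ divides $a$ in $\BC[M]$.

\par\medskip
The conclusion stated in [CZ, Theorem 1] is that $fa/d$ and $d/f$ are
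linear recurrences on some arithmetic progression, for some polynomial
$f\ne0$. Here $f$ is constant, because the roots of $d$ are simple. As
$M$ is uniquely divisible and the ring of linear recurrences is free
over $\BC[M]$, with $1$ in a basis, (1.1.2) follows.

Let $\CN$ be the ring of complex valued real analytic functions of
$t\in(0,\infty)$ which are algebraic over $\BC(t)$.

\begin{stm}{Lemma 1.2}
Let $Q>1$ and $a(n)=\sum_jc_j(Q^n)\mu_j^n$, a finite sum with
$c_j\in\CN$ and $\mu_j\in M$. If $a(n)=0$ for infinitely many $n>0$,
then $a(n)=0$ for all $n\ge0$.
\end{stm}
\begin{proof}
Write $M=Q^{\BQ}\times M'$. Absorbing rational powers of $t$ into the
$c_j$, we view $a$ as an element of $\CN[M']$. This is an integral
domain, algebraic over $\BC[t^{\BQ}][M']=\BC[M]$. If $a\ne0$, it
therefore divides a non-zero element of $\BC[M]$, which contradicts
(1.1.1).
\end{proof}

\section{Shintani descent}

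\para{2.1.}
Fix $m\ge1$. Put $\Gamma=G^{F^m}$ and $\pi(\alpha)=F^m(\alpha)\alpha\iv$
for $\alpha\in G$. Let $\Gamma\lp\sigma\rp$ and $\Gamma\lp F\rp$ be the
semidirect products in which the generator acts by $F$, with $\sigma$ of
order $m$ and $F$ of infinite order. Let $\CK$ be the Grothendieck group
of finite dimensional $\Gamma\lp F\rp$-modules. For a
$\Gamma\lp\sigma\rp$-module $V$ and $\lambda\in\BC^*$, let
$V\{\lambda\}$ be $V$ with $F$ acting as $\lambda\sigma$. Since $F^m$ is
central, every simple $\Gamma\lp F\rp$-module has this form.

For $V\in\CK$ and $r\ge1$, define a function $S_r(V)$ on $G^{F^r}$ by
\[
S_r(V)(g)=\Tr\bigl(\alpha\iv F^r(\alpha)\cdot F^r,V\bigr),
\qquad\pi(\alpha)=g.
\]
Here $\alpha\iv F^r(\alpha)\in\Gamma$, and the trace does not depend on
$\alpha$. Replacing $\alpha$ by $h\alpha$ gives
\begin{equation*}\tag{2.1.1}
S_r(V)(F^m(h)gh\iv)=S_r(V)(g)\qquad(h\in G^{F^r}).
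\end{equation*}

If $r$ divides $m$ and $V$ is a $\Gamma\lp\sigma\rp$-module, $S_r(V)$ is
the Shintani descent $\Sh_{F^m/F^r}(V)$ of its character on
$\Gamma\sigma^r$. We write $\Sh=\Sh_{F^m/F}$. Shintani descent is an
isometry [DM]. Thus, if we choose an extension $\wt\psi$ to
$\Gamma\lp\sigma\rp$ of each $\psi\in(\Irr\Gamma)^F$, the functions
$\Sh(\wt\psi)$ form an orthonormal basis of $C(G^F)$. Let $\Lambda_m$ be
their $\CA$-span. It contains $\Sh(V)$ for every
$\Gamma\lp\sigma\rp$-module $V$.

If $g=\pi(\alpha)\in G^F$, then $F^{km}(\alpha)=g^k\alpha$. Hence
\begin{equation*}\tag{2.1.2}
S_r(V\{\lambda\})|_{G^F}=\lambda^r\Sh(V)
\qquad\text{if }r\equiv1\pmod{m|G^F|}.
\end{equation*}

\para{2.2.}
Let $\Theta=\Sh_{F/F}$ be the twisting operator on $C(G^F)$. Its powers
are given by $(\Theta^kf)(g)=f(a\iv ga)$, where $F(a)=g^ka$. There is a
uniform $e_0$ with $g^{e_0}\in Z_G(g)^0$ for all $g\in G$, since the
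centralizers are fibers of one morphism of schemes of finite type over
$\BZ$. By Lang's theorem for $Z_G(g)^0$ we have $\Theta^{e_0}=1$. The
next lemma is of a kind that goes back to Kawanaka [K].

\begin{stm}{Lemma 2.3}
Let $f=\Sh(V)$ for a $\Gamma\lp\sigma\rp$-module $V$, and let $n$ be a
multiple of $me_0|\Gamma|$. Let $\gamma$ be an automorphism of $\Qab$
with $\gamma(\zeta_n)=\zeta_n^r$, where $r=1+km$, and let
$k'r\equiv k\pmod n$. Then
\[
\sum_{\rho\in\Irr G^F}\gamma(\lp f,\rho\rp)\,\rho=\Theta^{-k'}f.
\]
In particular $\lp f,\rho\rp\in\BQ(\zeta_{me_0})$ for all $\rho$.
\end{stm}
\begin{proof}
Let $g=\pi(\alpha)\in G^F$ and $x=\alpha\iv F(\alpha)\sigma$. Then
$x^m=\alpha\iv g\alpha$, so $x^r=\alpha\iv g^kF(\alpha)\sigma$. Choose
$a$ with $F(a)=g^{-k}a$ and put $\beta=a\iv\alpha$. Then
$x^r=\beta\iv F(\beta)\sigma$ and $\pi(\beta)=a\iv g^ra$. Therefore
\[
\gamma(f(g))=\Tr(x^r,V)=f(a\iv g^ra)=(\Theta^{-k'}f)(g^r).
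\]
The left side is $\sum\gamma(\lp f,\rho\rp)\rho(g^r)$, which proves the
formula. If $\gamma$ fixes $\zeta_{me_0}$, then $e_0$ divides $k'$,
which gives the last assertion.
\end{proof}

\section{Descent of the principal series}

\para{3.1.}
Let $B=TU$ be an $F$-stable Borel subgroup, with $T$ an $F$-stable
maximal torus, and let $W$ be the Weyl group. On the cocharacters of
$T$, $W$ and $q\iv F$ generate a finite group. Let $m_1$ be a uniform
multiple of its order, so that $(wF)^{m_1}=F^{m_1}$ on $T$ for all
$w\in W$. Put $\wt W=W\rtimes\lp\delta\rp$, where $\delta$ has order
$m_1$ and acts as $q\iv F$. Let $\bigoplus J_i$ be the graded
coinvariant algebra of $W$, and put
$d_w(t)=\sum_i\Tr(w\delta,J_i)t^i\in\BZ[t]$.

Let $\dot w$ be the Tits representatives for an $F$-stable pinning, and
put $Y_w=\{xU\mid x\iv F(x)\in U\dot wU\}$. The character of $G^F$ on
$\sum(-1)^iH^i_c(Y_w)$ is $R_w=\sum_\theta R^G_{T_w}(\theta)$, and each
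summand has degree $d_w(q)$. Define
\begin{equation*}\tag{3.1.1}
\Reg(t)=|W|\iv\sum_{w\in W}d_w(t)R_w=\sum_{\rho\in\Irr G^F}D_\rho(t)\rho.
\end{equation*}
Then $|W|D_\rho\in\BZ[t]$. By [DL, 7.5], $\Reg(q)$ is the regular
character, so $D_\rho(q)=\rho(1)$.

\begin{stm}{Proposition 3.2}
There is a uniform $m_2$ such that $\Reg(t)\in\Lambda_m[t]$ for every
multiple $m$ of $m_2$.
\end{stm}

The proof occupies 3.3--3.5, where $m$ is a multiple of $2m_1$.

\para{3.3.}
Let $\CP$ be the permutation module of $\Gamma\lp\sigma\rp$ on
$(G/U)^{F^m}$. For $n\in N_G(T)^{F^m}$, let $\mathsf T_n$ send $xU$ to
the sum of the $yU$ with $y\iv x\in UnU$. These operators form a basis
of $\End_\Gamma\CP$ [Y]. Put $\mathsf T_w=\mathsf T_{\dot w}$. For
$\lambda\in\Irr T^{F^m}$, let $e_\lambda$ be the mean of the
$\lambda(z)\iv\mathsf T_z$ over $z\in T^{F^m}$.

Let $\Xi$ be the set of $\lambda$ fixed by some $wF$. Such a $\lambda$
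factors through the norm to $T^{F^{m_1}}$. So $\Xi$ is a $\wt W$-set
independent of $m$, and, as $m/m_1$ is even, $\lambda$ is trivial on the
elements of order $2$. Put $e=\sum_{\lambda\in\Xi}e_\lambda$. The
algebra $\End_\Gamma(e\CP)$ has the basis $h=e_\lambda\mathsf T_w$
($\lambda\in\Xi$, $w\in W$). By Yokonuma's relations we have
$\mathsf T_we_\lambda=e_{w\lambda}\mathsf T_w$,
$\mathsf T_w\mathsf T_{w'}=\mathsf T_{ww'}$ when lengths add, and
\[
\mathsf T_s^2e_\lambda=q^me_\lambda+
 \epsilon(s,\lambda)(q^m-1)\mathsf T_se_\lambda
\]
for a simple reflection $s$. Here $\epsilon(s,\lambda)$ is $1$ if
$\lambda$ is trivial on the coroot of $s$, and $0$ otherwise. Thus this
algebra is the member $\CH_{q^m}$ of a family of algebras $\CH_t$ whose
structure constants are polynomials in $t$. Conjugation by $\sigma$
permutes the basis as $\delta$ does, and
$\CH_1\rtimes\lp\delta\rp=\BC^\Xi\rtimes\wt W$.

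For real $t>0$, $(e_\lambda\mathsf T_w)^*=\mathsf T_{w\iv}e_\lambda$
defines an antilinear anti-involution. Let $\operatorname{tr}$ be the
linear form taking $e_\lambda\mathsf T_w$ to $1$ if $w=1$, and to $0$
otherwise. For the form $\operatorname{tr}(h'h^*)$ the basis is
orthogonal, with square norms $t^{l(w)}$. Indeed, these polynomial
identities hold for all $t=q^m$, where $*$ is the adjoint on $\CP$ and
$\operatorname{tr}$ is a multiple of the trace. Hence $\CH_t$ is
semisimple for all $t>0$. By Tits' deformation argument, the primitive
central idempotents and the irreducible characters of $\CH_t$ and of
$\CH_t\rtimes\lp\delta\rp$ vary with $t$ as functions in $\CN$.

Let $E=(E_t)$ run over the families of $\delta$-stable simple
$\CH_t$-modules, and choose for each a family of extensions $\wt E_t$.
The matrix $X(t)=(\Tr(h\delta,\wt E_t))_{h,E}$ has linearly independent
columns for every $t>0$. It has the left inverse
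$X^+=({}^t\bar XX)\iv\,{}^t\bar X$, with entries in $\CN$. Each
$W$-orbit in $\Xi$ is $\delta$-stable, so $X$ is block diagonal with one
block for each orbit. The entries of $X(1)$ are sums of $|\wt W|$-th
roots of unity. The number of terms and the sizes of the blocks are
uniformly bounded. Thus

\par\medskip\noindent
(3.3.1) There is a uniform $n_1$ such that $n_1X^+(1)$ has its entries
in $\BZ[\zeta_{|\wt W|}]$.

\para{3.4.}
Let $L_h(m)$ be the Shintani descent of the function
$x\sigma\mapsto\Tr(xh\sigma,\CP)$ on $\Gamma\sigma$. We compute it in
two ways.

The $E$-isotypic part of $e\CP$ is $V_E\otimes E_{q^m}$, with $V_E$ a
simple $\Gamma$-module. On it $\sigma$ acts as $\sigma_E\otimes\delta$,
and $\sigma_E$ makes $V_E$ a $\Gamma\lp\sigma\rp$-module. Put
$b_E(m)=\Sh(V_E)\in\Lambda_m$. The isotypic parts which are not
$\delta$-stable contribute nothing to the trace. So, in matrix notation,
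\begin{equation*}\tag{3.4.1}
L(m)=X(q^m)\,b(m).
\end{equation*}

Next let $g=\pi(\alpha)\in G^F$, $x=\alpha\iv F(\alpha)$ and
$z\in T^{F^m}$. The trace of $x\mathsf T_{z\dot w}\sigma$ counts the
$yU\in(G/U)^{F^m}$ with $y\iv xF(y)\in Uz\dot wU$. Write
$z=a\cdot(wF)(a)\iv$ with $a\in T$, and put $v=\alpha ya$. The trace
becomes the number of fixed points on $Y_w$ of
$vU\mapsto g\iv F^m(v)N_w(z)U$, where $N_w:T^{F^m}\to T^{wF}$ is the
norm. We average over $z$ and apply the Lefschetz formula. For
$h=e_\lambda\mathsf T_w$ we find $L_h(m)=0$ unless
$\lambda=\theta\circ N_w$ with $\theta\in\Irr T^{wF}$, and in that case
\begin{equation*}\tag{3.4.2}
L_h(m)(g)=\sum_i(-1)^i\Tr(gF^m,H^i_c(Y_w)_\theta).
\end{equation*}
We define $L_h(0)$ by the same rule. Then
$\sum_\lambda L_{e_\lambda\mathsf T_w}(0)=R_w$.

\para{3.5.}
We now prove Proposition 3.2. Fix $E$ and $\rho\in\Irr G^F$, and put
$Q=q^{2m_1}$ and $\beta(n)=\lp b_E(2m_1n),\rho\rp$ for $n\ge1$. Each
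conjugate of $\beta(n)$ is an inner product of two unit vectors, so it
has absolute value at most $1$. Also $|G^F|\beta(n)\in\CA$. The simple
constituents of the modules $(e\CP)\{\zeta\}$, $\zeta^{m_1}=1$, form a
Galois stable set with at most $m_1\dim\CH_1$ elements, and $V_E$ is one
of them. So the degree of $\beta(n)$ is bounded independently of $n$. It
follows that $\beta$ takes finitely many values.

By (3.4.1) and (3.4.2),
\[
\beta(n)=\sum_hX^+_{E,h}(Q^n)\sum_ja_{hj}\,\xi_{hj}^n\,\mu_{hj}^n,
\]
with $a_{hj}\in\BZ$, $\mu_{hj}\in M$ and roots of unity $\xi_{hj}$, say
of order dividing $N$. On each residue class modulo $N$, some value of
$\beta$ occurs infinitely often. By Lemma 1.2, $\beta$ is constant on
that class, and its value is obtained by replacing $Q^n$ and
$\mu_{hj}^n$ by $1$. Therefore
\[
\beta(n)=\sum_\xi c_\xi\xi^n\quad(n\ge1),
\qquad n_1c_\xi\in\BZ[\zeta_{|\wt W|}],
\]
where $\xi$ runs over distinct roots of unity. Parseval's formula gives
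$\sum|\gamma(c_\xi)|^2\le1$ for every automorphism $\gamma$ of $\Qab$.
So at most $n_1^2$ of the $c_\xi$ are non-zero.

By Lemma 2.3, the $c_\xi$ and $\beta(1),\dots,\beta(2n_1^2)$ lie in
$\BQ(\zeta_{n_2})$ for a uniform $n_2$. If $\gamma$ fixes this field,
then $\sum c_\xi\xi^n=\sum c_\xi\gamma(\xi)^n$ for $1\le n\le2n_1^2$. By
the Vandermonde determinant, $\gamma$ permutes the $\xi$ with
$c_\xi\ne0$. These $\xi$ thus have uniformly bounded degree, and hence
uniformly bounded order.

Consequently there is a uniform $m_2$ such that $b(m)=b$ is the same for
all positive multiples $m$ of $m_2$. Lemma 1.2, applied to (3.4.1) for
sufficiently divisible $m$, gives $L(0)=X(1)b$. Summing over $\lambda$
we get $R_w=\sum_E\Tr(w\delta,\wt E_1)b_E$. Hence
\[
\Reg(t)=\sum_{E,i}\Tr\bigl(\delta,(\wt E_1\otimes J_i)^W\bigr)\,t^i\,b_E .
\]
The traces lie in $\CA$ and $b_E\in\Lambda_m$. This proves the
proposition.\qed

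\section{The Glauberman correspondence}

\para{4.1.}
We say that an assertion holds for \emph{admissible} $r$ if, for some
$N\ge1$, it holds for all primes $r\equiv1\pmod N$. The integer $N$ may
depend on all the data fixed beforehand. Such primes are infinite in
number, and enlarging $N$ makes them as large as we please. There is a
monic $d\in\BZ[t]$ of degree $\dim G$ with $|G^{F^r}|=d(q^r)$ for $r=1$
and for admissible $r$.

Let $r$ be admissible, and let $\sigma_r$ be the automorphism of
$G^{F^r}$ induced by $F$. Since $|G^{F^r}|\equiv|G^F|\pmod r$, the prime
$r$ does not divide $|G^{F^r}|$. Glauberman's theorem [I, 13.1, 13.6,
13.14] gives a bijection $\rho\mapsto\rho_r$ from $\Irr G^F$ onto
$(\Irr G^{F^r})^F$, signs $\varepsilon_\rho$, and extensions $\wh\rho_r$
of $\rho_r$ to $G^{F^r}\lp\sigma_r\rp$, such that
\begin{equation*}\tag{4.1.1}
\wh\rho_r(\sigma_r^jg)=\varepsilon_\rho\rho(g),\qquad
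\rho_r(g)\equiv\varepsilon_\rho\rho(g)\pmod r
\end{equation*}
for $g\in G^F$ and $j$ prime to $r$. We put $\rho_1=\rho$. The following
lemma is essentially known, see [D], [G1], [Co]. We recall Digne's
argument.

\begin{stm}{Lemma 4.2}
The polynomial $D_\rho$ divides $d$ in $\BQ[t]$. For admissible $r$ we
have $\varepsilon_\rho=1$ and $\rho_r(1)=D_\rho(q^r)$.
\end{stm}
\begin{proof}
The torus $T_w$ has type $w$ for $F^r$ as well. Let $R_w^{(r)}$ be the
analogue of $R_w$ for $F^r$; it is $F$-invariant. Let $U'$ be the
unipotent radical of a Borel subgroup containing $T_w$, and put
\[
Z=\{(x_i)\in G^{\BZ/r}\mid x_{i+1}\iv F(x_i)\in U'\text{ for all }i\}.
\]
This is a Deligne--Lusztig variety for the restriction of scalars of $G$
from $\mathbf F_{q^r}$ to $\Fq$. Since Deligne--Lusztig characters do
not depend on the Borel subgroup, its Lefschetz character is
$R_w^{(r)}$. The cyclic shift $c$ acts on $Z$ and commutes with $G^F$,
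and $Z^c$ has Lefschetz character $R_w$. For $g\in G^F$ the Lefschetz
numbers of $g$ and $gc$ on $Z$ are integers congruent modulo $r$. By
[DL, Theorem 3.2] the second is the Lefschetz number of $g$ on $Z^c$. So
$R_w^{(r)}(g)\equiv R_w(g)\pmod r$.

Summing over the $F$-orbits in $G^{F^r}$ and using (4.1.1), we get
$\lp R_w^{(r)},\rho_r\rp\equiv\varepsilon_\rho\lp R_w,\rho\rp\pmod r$.
Both sides are integers of absolute value at most $|W|^{3/2}$ by
[DL, 6.3, 6.8], so they are equal. Now (3.1.1) gives
$\rho_r(1)=\varepsilon_\rho D_\rho(q^r)$. Hence $d(q^r)/D_\rho(q^r)$ is
an integer for infinitely many $r$, and $D_\rho$ divides $d$. In
particular $D_\rho$ has no real zero greater than $1$. As $D_\rho(q)>0$,
we conclude that $\varepsilon_\rho=1$.
\end{proof}

\begin{stm}{Lemma 4.3}
Fix $m$, and let $r$ be $1$ or admissible. Let $V\in\CK$,
$f=S_r(V)|_{G^F}$ and $\chi\in C(G^{F^r})$. Then
\[
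(S_r(V)*\chi)|_{G^F}=\sum_{\rho\in\Irr G^F}
 \frac{d(q^r)}{D_\rho(q^r)}\,\lp f,\rho\rp\,\lp\chi,\rho_r\rp\,\rho .
\]
\end{stm}
\begin{proof}
For $r=1$ this is the usual formula for the convolution of class
functions. Otherwise, (2.1.1) says that
$\sigma_r^{-m}g\mapsto S_r(V)(g)$ is a class function on the coset
$\sigma_r^{-m}G^{F^r}$. It is therefore a combination of the
$\wh\rho_r$, and by (4.1.1)
\[
S_r(V)(g)=\sum_\rho\lp f,\rho\rp\,\wh\rho_r(\sigma_r^{-m}g)
\qquad(g\in G^{F^r}).
\]
In the representation $\rho_r$, the element $\sum\chi(h)h\iv$ acts by
the scalar $|G^{F^r}|\lp\chi,\rho_r\rp/\rho_r(1)$. The formula now
follows from (4.1.1) and Lemma 4.2.
\end{proof}

\section{Character sheaves}

\para{5.1.}
Let $\wh G^F$ be the set of $F$-stable character sheaves. For
$A\in\wh G^F$ we choose $\phi_A:F^*A\to A$ \emph{normalized} as in
[L2, 25.1]. This means that, at the $F^n$-fixed points of a dense open
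part of the support, the eigenvalues of the $n$-th iterate of $\phi_A$
are roots of unity times $q^{nc/2}$, where $c$ is the codimension of the
support. It determines $\phi_A$ up to a root of unity. Let
$\chi_{A,r}\in C(G^{F^r})$ be the characteristic function for the $r$-th
iterate, and put $\chi_A=\chi_{A,1}$. The function $\chi_{A,r}$ is
$F$-invariant. We use the following results of Lusztig, which hold in
every characteristic by [L4].

\par\medskip\noindent
(5.1.1) The $\chi_A$, $A\in\wh G^F$, form an orthonormal basis of
$C(G^F)$, and their values lie in $\Qab$ [L2, \S25].

\par\medskip\noindent
(5.1.2) The cuspidal character sheaves are the shifted extensions by
zero of the cuspidal local systems of [L1, \S2]. Such a sheaf $A$ lives
on $Z_G^0C$, for a conjugacy class $C$, and $Z_G(g)^0/Z_G^0$ is
unipotent for $g\in C$. The function $\chi_{A,r}$ has values in $\CA$,
and transforms by a linear character under translation by
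$(Z_G^0)^{F^r}$ [L2, \S3, 23.1].

\par\medskip\noindent
(5.1.3) Every $\chi_A$ is a linear combination of functions $\chi_K$,
where $K$ is induced from an $F$-stable cuspidal character sheaf $A_0$
on an $F$-stable Levi subgroup $L$ [L2, 10.4, 10.6]. If $q^r$ is large,
then $\chi_{K,r}=\pm R_L^G(\chi_{A_0,r})$, with a sign independent of
$r$ [L3, Proposition 9.2].

\begin{stm}{Lemma 5.2}
For $A\in\wh G^F$ and $V\in\CK$ there is an element $V*A\in\CK$ such
that $S_r(V*A)=S_r(V)*\chi_{A,r}$ for all $r\ge1$.
\end{stm}
\begin{proof}
Put $\kappa(\beta)=\pi(\beta)\iv$. For $x,y\in\Gamma$ and $r\ge0$ we
have
\[
\kappa(xF^r(\beta)y\iv)=xF^r(\kappa(\beta))x\iv .
\]
The $G$-equivariant structure of $A$ is unique, and so is compatible
with $\phi_A$. Hence the maps $\beta\mapsto xF^r(\beta)y\iv$ lift to
$\kappa^*A$, compatibly with composition. The dual $H_i$ of
$H^i_c(G,\kappa^*A)$ becomes a $(\Gamma\times\Gamma)\lp F\rp$-module.
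Let $(x,y)F^r$ act on $V$ as $yF^r$, and put
\[
V*A=\sum_i(-1)^i(H_i\otimes V)^{1\times\Gamma}.
\]
Let $g=\pi(\alpha)\in G^{F^r}$ and $x=\alpha\iv F^r(\alpha)$. Then
$\operatorname{ad}(x)F^r=
\operatorname{ad}(\alpha)\iv F^r\operatorname{ad}(\alpha)$, and
Grothendieck's trace formula gives
\[
S_r(V*A)(g)=|\Gamma|\iv\sum_{y\in\Gamma}\Tr(yF^r,V)
 \sum_{\beta:\,xF^r(\beta)=\beta y}
 \chi_{A,r}(\alpha\kappa(\beta)\alpha\iv).
\]
Put $\beta'=\alpha\beta$ and $g'=\pi(\beta')$. The condition on
$(y,\beta)$ says that $g'\in G^{F^r}$ and $y=\beta'^{-1}F^r(\beta')$.
Moreover $\alpha\kappa(\beta)\alpha\iv=g'^{-1}g$. Each $g'$ arises from
$|\Gamma|$ elements $\beta'$, so the right side is
$\sum_{g'}S_r(V)(g')\chi_{A,r}(g'^{-1}g)$.
\end{proof}

\begin{stm}{Lemma 5.3}
Let $A\in\wh G^F$. For admissible $r$, $\chi_{A,r}$ is a linear
combination of the $\rho_r$, $\rho\in\Irr G^F$.
\end{stm}
\begin{proof}
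The character sheaves are partitioned into finite series $\wh G_\CL$,
indexed by the $W$-orbits of Kummer local systems $\CL$ on $T$. If $w$
fixes $\CL$, then $\CL$ gives a local system on
$\{(h,xB)\mid x\iv hx\in BwB\}$ through the $T$-component of
$x\iv hx\in U\dot wTU$. Let $K_w^\CL$ be its direct image with compact
support on $G$. Each member of $\wh G_\CL$ is a direct summand of an
iterated extension of shifts of these complexes [L2, 2.4, \S12].

We recall why different series have zero convolution. Let
$\CL'\notin W\CL$. The stalk at $g$ of the convolution of $K_w^\CL$ and
$K_{w'}^{\CL'}$ is the cohomology with compact support of a local system
on
\[
\{(h,xB,x'B)\mid x\iv hx\in BwB,\ x'^{-1}h\iv gx'\in Bw'B\}.
\]
Fix $xB$ and $x'B$, and let $S$ be a maximal torus in
${}^xB\cap{}^{x'}B$. It acts freely on the fiber by $h\mapsto hz$. On
each orbit the local system is identified with $\CL\otimes(y\CL')\iv$
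for some $y\in W$. This is non-trivial, so the cohomology vanishes.

Thus $C(G^{F^r})$ is the direct sum of the spans of the series, and
these annihilate each other under convolution. Each of them is therefore
spanned by irreducible characters. If $A\in\wh G_\CL$, it follows that
$\chi_{A,r}$ has at most $|\wh G_\CL|$ constituents. They are permuted
by $\sigma_r$, so they are all fixed once $r>|\wh G_\CL|$.
\end{proof}

\begin{stm}{Lemma 5.4}
Let $A\in\wh G^F$.
\par
{\rm(i)} There are $c_i\in\Qab$, and $F$-stable cuspidal character
sheaves $A_i$ on $F$-stable Levi subgroups $L_i$, such that
$\chi_{A,r}=\sum_ic_iR_{L_i}^G(\chi_{A_i,r})$ for admissible $r$.
\par
{\rm(ii)} There is $n\ge1$ such that $n\lp\chi_{A,r},\psi\rp\in\CA[1/p]$
for admissible $r$ and all $\psi\in\Irr G^{F^r}$.
\end{stm}
\begin{proof}
Let $K$ be as in (5.1.3). It is a direct sum of character sheaves with a
common support, whose codimension is that of the support of $A_0$. On a
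dense open part of it, $K$ is the direct image of the pull-back of $A_0$
under a finite covering. So the eigenvalues of Frobenius on the
multiplicity spaces of the $F$-stable summands are roots of unity. For
admissible $r$ the other summands are not $F^r$-stable. Hence the
coefficients of $\chi_{K,r}$ on the $\chi_{A',r}$ are the same for
admissible $r$ as for $r=1$. They lie in $\CA$, and (i) follows from
(5.1.3).

Lusztig induction preserves virtual characters, so in (ii) we may assume
that $A$ is cuspidal. If $\lp\chi_{A,r},\psi\rp\ne0$, then
$\chi_{A,r}\bar\psi$ is constant on the orbits of
$(Z_G^0\times G)^{F^r}$, acting by translation and conjugation. By
(5.1.2), an orbit in the support has $|G^{F^r}|/(p^an')$ elements, where
$n'\le|Z_G(g)/Z_G(g)^0|\cdot|Z_G^0\cap G_{\mathrm{der}}|$ with $g\in C$.
This proves (ii).
\end{proof}

\section{Lusztig's conjecture}

We can now state the main result.

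\begin{stm}{Theorem 6.1}
Let $G$ be any connected reductive group over any finite field $\Fq$.
There is an integer $m_0$, depending only on the root datum of $G$, such
that the following hold for every multiple $m$ of $m_0$.
\par
{\rm(i)} There is a bijection $A\mapsto\psi_A$ from $\wh G^F$ onto
$(\Irr G^{F^m})^F$ such that, for each extension $\wt\psi_A$ of $\psi_A$
to $G^{F^m}\lp\sigma\rp$,
\[
\Sh_{F^m/F}(\wt\psi_A)=\nu\,\chi_A
\]
with $\nu$ a root of unity.
\par
{\rm(ii)} The normalized $\phi_A$ can be chosen so that
$|W|\lp\chi_A,\rho\rp\in\BZ[\zeta_{m_0}]$ for all $\rho\in\Irr G^F$. We
have $\Theta\chi_A=\lambda_A\chi_A$ for a root of unity $\lambda_A$. For
any such choice of $\phi_A$, the scalars $\nu$ attached to the $m$
extensions of $\psi_A$ are the $m$ solutions of $\nu^m=\lambda_A\iv$.
\par
{\rm(iii)} For admissible primes $r$ we have
$\chi_{A,r}=\sum_{\rho\in\Irr G^F}\lp\chi_A,\rho\rp\,\rho_r$.
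\end{stm}

All conjugates of $\lp\chi_A,\rho\rp$ have absolute value at most $1$.
So by (ii) these numbers lie in a finite set depending only on the root
datum. That $\chi_A$ is an eigenvector of $\Theta$ is known; see [S2],
and [DLM] for the eigenvalues in the cuspidal case. Part (iii) is the
identity of [G2, Conjecture 2.8]. The conjecture asks for it for all
large $r$ congruent to $1$ modulo the exponent of $G^F$, and we do not
prove it with that modulus.

Suppose that all simple components of $G$ have type $A$. Let $s$ be an
$F$-fixed semisimple element of the dual group, $W_s^0$ the Weyl group
of its connected centralizer, and $\Omega_s$ the component group of its
centralizer. Let $E$ represent an $F$-stable $\Omega_s$-orbit in
$\Irr W_s^0$. Let $\Omega$ be the stabilizer of $E$, and $\Omega_F$ its
group of $F$-coinvariants. We let $(s,E)$ run over such pairs, with one
$s$ in each $F$-stable class.

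\begin{stm}{Corollary 6.2}
Let $G$ be of type $A$, split or not, with $p$ and $q$ arbitrary. The
irreducible characters of $G^F$ can be labelled $\rho^{s,E}_{\xi,b}$,
with $(\xi,b)\in\Irr(\Omega^F)\times\Omega_F$, and the $F$-stable
character sheaves $A^{s,E}_{a,\eta}$, with
$(a,\eta)\in\Omega^F\times\Irr(\Omega_F)$, so that for
$A=A^{s,E}_{a,\eta}$
\[
\chi_A=\frac{\zeta_A}{|\Omega^F|}\sum_{\xi,b}
 \overline{\xi(a)\eta(b)}\,\rho^{s,E}_{\xi,b}.
\]
Here $\zeta_A$ is the root of unity which {\rm[B]} gives for
$\chi_{A,r}$, for a fixed admissible $r$. These Fourier transforms are
Shintani descents of irreducible characters, up to roots of unity.
\end{stm}
\begin{proof}
For large $q$ the formula is the main theorem of [B]. We apply it to
$F^r$, with $r$ admissible, and to the $F$-stable classes $s$. Then
$F^r$ acts on $W_s^0$, on $\Omega_s$ and on the corresponding series of
character sheaves as $F$ does. By Theorem 6.1 (iii), the characters
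occurring in these formulas are exactly the $\rho_r$. Give $\rho$ the
label of $\rho_r$. The formula follows from (iii), and the last
assertion from (i).
\end{proof}

Thus the restriction on $p$ in [S4, Theorem 7.9 (i)] is unnecessary, and
the answer to Bonnaf\'e's question on $SU_n$ is affirmative. The main
step towards the theorem is the following.

\begin{stm}{Proposition 6.3}
For $A\in\wh G^F$ there is a unique $\mu=\mu(A,F)\in M_1$ such that
\begin{equation*}\tag{6.3.1}
\chi_{A,r}=\mu^{r-1}\sum_\rho\lp\chi_A,\rho\rp\,\rho_r
\qquad\text{for admissible }r.
\end{equation*}
It lies in $\CA[1/p]$. For every multiple $m$ of $m_2$ there are
$\psi_A\in(\Irr G^{F^m})^F$ and a root of unity $\zeta$ with
$\chi_A=\zeta\mu\Sh(\wt\psi_A)$.
\end{stm}
\begin{proof}
Fix a multiple $m$ of $m_2$. In this proof $r$ is $1$ or admissible. By
Proposition 3.2 we can write $\Reg(t)=\sum_j\xi_jt^{i_j}\Sh(V_j)$, with
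roots of unity $\xi_j$ and $\Gamma\lp\sigma\rp$-modules $V_j$. Put
$V=\sum_jV_j\{\xi_jq^{i_j}\}$. By (2.1.2), $S_r(V)|_{G^F}=\Reg(q^r)$.

Decompose $V*A=\sum_ja_jV'_j\{\xi'_j\mu_j\}$ into simple modules, with
$a_j\in\BZ$, $\mu_j\in M$ and roots of unity $\xi'_j$. Put
\[
y=\sum_ja_j\xi'_j\Sh(V'_j)[\mu_j]\in\Lambda_m[M].
\]
By (2.1.2) and Lemmas 5.2 and 4.3,
\begin{equation*}\tag{6.3.2}
y(r)=S_r(V*A)|_{G^F}=d(q^r)\sum_\rho\lp\chi_{A,r},\rho_r\rp\,\rho .
\end{equation*}

The coordinates of $y(r)/d(q^r)$ in the basis $\Irr G^F$ lie in a fixed
finitely generated field. By Lemma 5.4 they lie in $n\iv\CA[1/p]$. Hence
they lie in a fixed number field, and in a finitely generated subring of
it. By (1.1.2) we have $y=d([q])\,x$ for some
$x=\sum x_\mu[\mu]\in C(G^F)[M]$. Since $d$ is monic with integer
coefficients, multiplication by $d([q])$ is injective on
$(C(G^F)/\Lambda_m)[M]$, as one sees from the terms with $|\mu|$
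maximal. Therefore all $x_\mu$ lie in $\Lambda_m$.

By (6.3.2), $x(r)=\sum\lp\chi_{A,r},\rho_r\rp\rho$. This has norm $1$,
by Lemma 5.3 and (5.1.1). So (1.1.1) gives
\[
\sum_{\mu,\mu'}\lp x_\mu,x_{\mu'}\rp\,[\mu\bar\mu']=[1]
\qquad\text{in }\BC[M].
\]
Let $c$ be the largest, or the smallest, of the $|\mu|$ with
$x_\mu\ne0$. The coefficient of $[c^2]$ on the left is
$\sum_{|\mu|=c}\|x_\mu\|^2>0$. So $c=1$ in both cases, and
$\sum_\mu\|x_\mu\|^2=1$.

The coordinates of the $x_\mu$ in the orthonormal basis $\Sh(\wt\psi)$
belong to $\CA$, and the squares of their absolute values add up to $1$.
Hence exactly one of them is non-zero, and it is a root of unity. Thus
\begin{equation*}\tag{6.3.3}
x=\zeta\Sh(\wt\psi_A)[\mu],\qquad\mu\in M_1.
\end{equation*}
Evaluating at $1$ and at $r$ gives the formula for $\chi_A$ and (6.3.1).
The latter determines $\mu$, since $M$ is torsion free; so $\mu$ does
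not depend on $m$. By (5.1.1), $\mu\in\Qab$. By (6.3.1) and Lemma 5.4
(ii), $\mu$ is integral at every prime not above $p$.
\end{proof}

\section{Proof of Theorem 6.1}

Proposition 6.3 already gives the conjecture with scalars of absolute
value one. We show next that $\mu(A,F)=1$. As $\mu\in M_1\cap\Qab$, it
is enough to prove that $\mu$ or $\mu\iv$ is an algebraic integer. Note
that $\mu$ does not depend on the choice of the normalized $\phi_A$.

\begin{stm}{Lemma 7.1}
We have $\mu(A,F^k)=\mu(A,F)^k$ for all $k\ge1$.
\end{stm}
\begin{proof}
We may assume that $k$ is prime. Take $m$ divisible by $km_2$, and keep
the notation of the last proof. Put $\mu'=\mu(A,F^k)$ and
$\lambda=\mu q^{\dim G}$. For a root of unity $\xi$, let $a_\xi\in\BZ$
be the multiplicity of $\wt\psi_A\{\xi\lambda\}$ in $V*A$. By (6.3.3)
the coefficient of $[\lambda]$ in $y$ is $\zeta\Sh(\wt\psi_A)$, so
$\sum a_\xi\xi=\zeta$. Then $c=\sum a_\xi\xi^k$ is congruent to
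$\zeta^k$ modulo $k\CA$, and so $c\ne0$.

Apply (2.1.2) to $F^k$. For admissible $r$ we get
$S_{kr}(V*A)|_{G^{F^k}}=y'(r)$, where
\[
y'=\sum_ja_j\xi_j'^{\,k}\Sh_{F^m/F^k}(V'_j)[\mu_j^k].
\]
The coefficient of $[\lambda^k]$ in $y'$ has inner product $c$ with
$\Sh_{F^m/F^k}(\wt\psi_A)$, so it is non-zero. On the other hand
$S_{kr}(V*A)=S_{kr}(V)*\chi_{A,kr}$, and $S_{kr}(V)|_{G^{F^k}}$ is a
polynomial in $q^{kr}$. By Lemmas 4.2 and 4.3 and (6.3.1), all applied
to $F^k$, $y'(r)$ is $\mu'^{\,r}$ times a polynomial in $q^{kr}$. By
(1.1.1), $\lambda^k\in\mu'q^{\BZ}$. Comparing absolute values gives
$\mu^k=\mu'$.
\end{proof}

\para{7.2.}
Let $I$ be the group of automorphisms of $\Qab$ fixing the roots of
unity of order prime to $p$. It is the inertia group at $p$, so it
preserves every valuation above $p$. We describe an irreducible
equivariant local system on the class $C$ of $g$ by a pair $(C,\eta)$,
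with $\eta$ an irreducible character of $A_G(g)=Z_G(g)/Z_G(g)^0$. We
need one consequence of the classification of cuspidal pairs
([L1], [LS], [Sp]; see also the tables in [DLM]).

\par\medskip\noindent
(7.2.1) Let $H$ be almost simple and simply connected. Let $(C,\eta)$
and $(C',\eta')$ be cuspidal pairs on unipotent classes of $H$, with the
same central character and with $\dim C=\dim C'$. Then $C=C'$ and
$\eta'=\gamma\circ\eta$ for some $\gamma\in I$. If $H$ is of classical
type, then $\eta$ is fixed by $I$.

\par\medskip
Indeed, for classical types, and for good $p$, there is at most one such
pair for each central character. In the other cases distinct pairs of
this kind occur only on the regular class, on the class $E_8(a_1)$ for
$p=2$, and on the class $E_8(a_3)$ for $p=3$. There the component group
is cyclic, and $\eta,\eta'$ are faithful characters whose ratio has
$p$-power order.

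\begin{stm}{Lemma 7.3}
If $G$ is almost simple and simply connected and $A$ is cuspidal, then
$\mu(A,F)=1$.
\end{stm}
\begin{proof}
Let $A$ correspond to $(C,\eta)$, and choose $g=su\in C$ with semisimple
part $s\in T$. By Lemma 7.1 we may assume that $F$ is split, $q$ is a
square, $F(g)=g$, and $F$ acts trivially on $A_G(g)$. Let $\tau$ be the
Chevalley anti-automorphism of $G$. It commutes with $F$ and is the
identity on $T$.

The group $H=Z_G(s)$ is connected, semisimple and $\tau$-stable. The
pair $(C,\eta)$ corresponds to a cuspidal pair on the class of $u$ in
$H$ [L1, 2.10]. This pair is determined by its pull-back to the simply
connected cover of $H$, which is a product of cuspidal pairs on the
almost simple factors. The lift of $\tau$ preserves each factor and
fixes its center. Since $\tau(xyx\iv)=\tau(x)\iv\tau(y)\tau(x)$,
pull-back by $\tau$ inverts the central character. So does passage to
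the dual local system. Both operations preserve cuspidality and the
dimension of the class. At most one factor is of exceptional type. Hence
(7.2.1) shows that $\tau^*A$ corresponds to $(C,\gamma\circ\bar\eta)$
for some $\gamma\in I$.

Let $c$ be the codimension of $C$. Up to one root of unity, the value of
$\chi_{A,r}$ at the twist of $g$ by $a\in A_G(g)$ is $q^{rc/2}\eta(a)$.
Therefore $\chi_{A,r}\circ\tau$ and $\gamma\circ\overline{\chi_{A,r}}$
differ by a root of unity. Composition with $\tau$ permutes
$\Irr G^{F^r}$. By (6.3.1), the numbers
\[
\mu^{r-1}\lp\chi_A,\rho\rp\qquad\text{and}\qquad
\gamma(\mu)^{1-r}\gamma\bigl(\overline{\lp\chi_A,\rho\rp}\bigr)
\qquad(\rho\in\Irr G^F)
\]
thus agree up to order and roots of unity. Let $v$ be a valuation above
$p$. Letting $r$ tend to infinity, we get
$v(\mu)=-v(\gamma(\mu))=-v(\mu)$. So $v(\mu)=0$. As $\mu\in\CA[1/p]$, it
is an algebraic integer.
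\end{proof}

\begin{stm}{Lemma 7.4}
We have $\mu(A,F)=1$ for every $G$ and every $A\in\wh G^F$.
\end{stm}
\begin{proof}
Call a sequence $f_r\in C(G^{F^r})$ \emph{integral} if, for some
$n\ge1$, $nf_r$ is an $\CA$-combination of characters for admissible
$r$. By (6.3.1), $\mu^{-r}\chi_{A,r}$ is always integral, and
$\chi_{A,r}$ is integral if and only if $\mu=1$. Lusztig induction
preserves integrality. So by Lemma 5.4 (i) we may assume that $A$ is
cuspidal.

Let $\iota:G'\to G$ be a central isogeny, where $G'$ is the product of a
torus and of simply connected almost simple groups. Then $\iota^*A$ is a
direct sum of cuspidal character sheaves $A_i$, each an external
product. By Lemma 7.1 we may replace $F$ by a power. So we may assume
that $F$ preserves the factors and the $A_i$, and that
$\chi_{A,r}\circ\iota=\sum n_i\chi_{A_i,r}$ with positive integers
$n_i$. On a torus the characteristic functions are linear characters, up
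to roots of unity. With Lemma 7.3 this shows that each $\chi_{A_i,r}$ is
integral, so $\mu(A_i,F)=1$. By (6.3.1) the multiplicities in
$\chi_{A,r}\circ\iota$ are then independent of $r$, and they are not all
zero. But $\mu^{-r}\chi_{A,r}\circ\iota$ is integral. Hence $\mu\iv$ is
an algebraic integer.
\end{proof}

\para{7.5.}
We now complete the proof of Theorem 6.1, with $m_0=2m_2e_0$.
Proposition 6.3 and Lemma 7.4 give (iii) and the formula in (i). The map
$A\mapsto\psi_A$ is bijective, because the $\chi_A$ and the
$\Sh(\wt\psi)$ are both bases.

For (ii), choose $\phi_A$ so that $\chi_A$ is exactly the Shintani
descent of an irreducible character of $G^{F^{m_2}}\lp\sigma\rp$. By
Lemma 2.3, $\lp\chi_A,\rho\rp\in\BQ(\zeta_{m_0})$. Write
\[
\lp\chi_A,\rho\rp\,d(t)/D_\rho(t)=\sum_ic_{\rho,i}t^i,
\]
and let $\Phi_i$ be the operator $\rho\mapsto c_{\rho,i}\rho$ on
$C(G^F)$. Let $V$ be a $\Gamma\lp\sigma\rp$-module. By (iii) and Lemmas
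4.3 and 5.2,
\[
S_r(V*A)|_{G^F}=\sum_iq^{ri}\,\Phi_i(\Sh V)
\]
for admissible $r$. By (2.1.2) the left side is the value at $r$ of an
element of $\Lambda_m[M]$. So (1.1.1) shows that $\Phi_i$ preserves the
free $\CA$-module $\Lambda_m$, and the $c_{\rho,i}$ are algebraic
integers. The leading coefficient of $D_\rho$ lies in $|W|\iv\BZ$, and
$d$ is monic. Hence $|W|\lp\chi_A,\rho\rp$ is an algebraic integer.

Finally, let $\phi_A$ be any choice as in (ii), and let
$\Sh(\wt\psi_A)=\nu\chi_A$. Let $n$ be a common multiple of
$me_0|\Gamma|$ and of the order of $\nu$. Since $m$ is even, there is
$k$ such that $k$ and $r=1+km$ are both prime to $n$. In Lemma 2.3,
$\gamma$ then fixes the $\lp\chi_A,\rho\rp$, and
$k'\equiv k\pmod{e_0}$. We obtain $\Theta^{-k}\chi_A=\nu^{km}\chi_A$. As
$k$ is invertible modulo $n$ and $\Theta^n=1$, this gives
$\Theta\iv\chi_A=\nu^m\chi_A$, that is, $\nu^m=\lambda_A\iv$. Changing
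the extension multiplies $\nu$ by an arbitrary $m$-th root of unity. The
theorem is proved.\qed

\end{document}
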